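\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}

\title[Prescribed Gauss curvature over large domains]{On the prescribed Gauss curvature problem\\ for graphs over large domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Heinz, a surface with Gauss curvature at most $-1$ cannot be a graph over a large disc. We show that no obstruction of this kind survives in high dimensions. For $n\geq 25$, every smooth nowhere vanishing function on $\R^n$ is, on any given bounded domain, the Gauss curvature of a smooth graph with arbitrarily small slope. In particular, there are graphs of constant curvature $-1$ over arbitrarily large balls. The proof starts from an explicit oscillatory construction, which already disproves the analogue of Heinz's estimate for $n\geq 6$. We then solve the equation exactly, using a weighted energy estimate for an ultrahyperbolic operator and a Nash--Moser iteration.
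\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Negative curvature limits the size of a surface in $\R^3$. Hilbert \cite{Hi} proved that a surface of constant negative curvature is never complete, and Efimov \cite{Ef} reached the same conclusion assuming only $K\leq -1$. For graphs there is a quantitative statement, due to Heinz \cite{He}: the Gauss curvature of a $C^2$ graph over a disc of radius $R$ satisfies
\begin{equation}\label{heinz}
\inf |K|\leq 3e^2R^{-2}.
\end{equation}
Estimates of this type for hypersurfaces of $\R^{n+1}$ were studied by Chern \cite{Ch} and Flanders \cite{Fl}. Later results on the scalar and higher order mean curvatures of nonconvex graphs assume a bound on the second fundamental form or on the mean curvature, see \cite{El,HV,Fo}.

We are concerned with the Gauss (or Gauss--Kronecker) curvature, the product of the $n$ principal curvatures. The graph of $u\colon\Omega\subset\R^n\to\R$ has Gauss curvature $K$ exactly when
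\begin{equation}\label{gauss}
\cK(u):=\frac{\det D^2u}{(1+|Du|^2)^{\frac{n+2}{2}}}=K .
\end{equation}
If $Du$ is injective, for instance if $u$ is strictly convex, a change of variables gives the classical necessary condition
\begin{equation}\label{mass}
\int_\Omega |K|\,dx\leq\int_{\R^n}(1+|p|^2)^{-\frac{n+2}2}\,dp=|B_1|.
\end{equation}
On a ball of radius $R$ this implies $\inf|K|\leq R^{-n}$. The content of \eqref{heinz} is that for $n=2$ such a bound holds without injectivity.

Figalli and Kehle \cite{FK} studied \eqref{gauss} for $K<0$ and Lorentzian Hessians, that is, Hessians with one negative and $n-1$ positive eigenvalues. They proved that, on a lens-shaped domain, every sufficiently small perturbation of the curvature of a given Lorentzian graph is again the curvature of a graph. They also pointed out that the existence of hypersurfaces of prescribed negative curvature in the large is open for $n\geq3$. The first question in this direction is whether there is any restriction, like \eqref{heinz} or \eqref{mass}, linking the size of $K$ to the size of $\Omega$.

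The purpose of this paper is to show that in high dimensions there is none. Our main result, Theorem~\ref{main}, solves \eqref{gauss} on every bounded domain and for every smooth $K$ without zeros, provided $n\geq25$. It rests on the construction of Section~\ref{sec:large}. That construction shows that the analogue of \eqref{heinz} fails for all $n\geq6$, and that an integral version of it fails for Lorentzian Hessians for all $n\geq3$. The existence of \emph{entire} graphs with $K\leq-1$ is not settled here, see Section~\ref{sec:end}.

Several of our tools have a history. Producing a large term of definite sign from the square of an oscillation goes back to Nash \cite{Na}. This idea was applied to weak solutions of the Monge--Amp\`ere equation in \cite{LP}. Baer and Jerison \cite{BJ} used lacunary oscillations to make the Hessian determinant large as a distribution when $n\geq3$, whereas we need it to be large at every point. Nash--Moser iteration has been used for the local solvability of equations that are neither elliptic nor hyperbolic in \cite{GY,NM}. Our linear estimate is a Carleman estimate under a pseudoconvexity condition, as in \cite[Chapter XXVIII]{Ho}, and our iteration is a variant of Moser's \cite{Mo}. We need uniform constants in both, so we give full proofs.

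\section{Almost flat graphs with large negative Gauss curvature}\label{sec:large}

In this section we prove the following result.

\begin{theorem}\label{large}
Let $\Omega\subset\R^n$ be a bounded open set and let $\kappa,\varepsilon>0$.
\begin{enumerate}
\item[(i)] If $n\geq6$, there is $u\in C^\infty(\overline\Omega)$ with $\|u\|_{C^1}\leq\varepsilon$ and $\cK(u)\leq-\kappa$ everywhere.
\item[(ii)] If $n\geq3$, there is $u\in C^\infty(\overline\Omega)$ with $\|u\|_{C^1}\leq\varepsilon$ such that $D^2u$ is Lorentzian everywhere and $\cK(u)\leq-\kappa$ outside a set of measure at most $\varepsilon$.
\end{enumerate}
\end{theorem}

\begin{remark}
Statement (ii) is false for $n=2$. Indeed, the identity
\[
\int\varphi\det D^2u=-\frac12\int\operatorname{cof}(D^2\varphi)(Du,Du),\qquad\varphi\in C_c^\infty(\Omega),
\]
gives an interior bound for the total curvature of a saddle graph with bounded slope.
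\end{remark}

The idea is as follows. For $t,z\in\R^m$, the Hessian of $t\cdot z+g(z)$ has determinant $\pm1$ whatever $g$ is, while the $tt$-block of its inverse is $-D^2g$. If we add a term $t\cdot\zeta(w)$ depending on a new variable $w$, the Schur complement in the $w$-direction gains the term $D^2g(\zeta',\zeta')$. This is large when $\zeta$ oscillates rapidly. We use one variable $w_+$ where $D^2g$ has a positive direction and another variable $w_-$ where it has a negative one. To keep the Hessian nondegenerate, the oscillations are switched on one frequency at a time.

\subsection{The construction}
Let $m\in\{1,2\}$ and $\T=\R/2\pi\mathbb Z$. Fix $g\in C^\infty(\T^m)$ and $e_1,e_2,e_3\in\R^m$, and set
\[
U_i^\pm=\{z\in\T^m:\ \pm D^2g(z)(e_i,e_i)>0\}.
\]
Fix smooth functions $h_\pm\colon\T^m\to[0,1]$ supported in $\bigcup_iU_i^\pm$. Choose smooth $\rho_i^\pm\colon\T^m\to[0,1]$ supported in $U_i^\pm$, with $\max_i\rho_i^\pm=1$ on $\operatorname{supp}h_\pm$. We extend $e_k$ and $\rho_k^\pm$ to all $k\geq1$ with period three in $k$.

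For a large integer $N$ put
\[
\Lambda=4^N,\qquad\eta=N^{-4},\qquad M_\pm(z)=2^{Nh_\pm(z)}\in[1,\Lambda^{1/2}].
\]
Throughout the paper, constants $c,C>0$ do not depend on $N$. Take a smooth $\chi\colon\R\to[0,1]$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$, and define
\[
\chi_k^\pm=\chi(Nh_\pm\rho_k^\pm-k),\qquad
\zeta^\pm(z,w)=\sum_{k=1}^N\chi_k^\pm(z)\cos(2^kw)\,e_k .
\]
Note that $\chi_k^\pm$ and all its derivatives vanish at $z$ unless $2^k<M_\pm(z)$. Summing a geometric series gives $|\partial_w\zeta^\pm|\leq CM_\pm$.

Let $q^\pm=D^2g(\partial_w\zeta^\pm,\partial_w\zeta^\pm)$. Its mean with respect to $w$ is
\[
\bar q^\pm=\frac12\sum_k4^k(\chi_k^\pm)^2D^2g(e_k,e_k),
\]
and every nonzero term of this sum has the sign $\pm$. We claim that
\begin{equation}\label{mean}
1\pm\bar q^\pm\geq cM_\pm^2 .
\end{equation}
This is clear where $Nh_\pm\leq4$. At any other point choose $i$ with $\rho_i^\pm=1$, and then $k\equiv i \pmod 3$ with $Nh_\pm-4<k\leq Nh_\pm-1$. Then $\chi_k^\pm=1$ and $2^k\geq M_\pm/16$. Since $\pm D^2g(e_i,e_i)\geq c$ on $\operatorname{supp}\rho_i^\pm$, this proves \eqref{mean}.

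Let $\Phi^\pm(z,w)$ be the solution of $\partial_w^2\Phi^\pm=\bar q^\pm-q^\pm$ that is periodic in $w$ with mean zero. The $(k,l)$ term of $q^\pm$ carries a factor $2^{k+l}$, and its nonzero frequencies lie between $\frac12\max(2^k,2^l)$ and $2\max(2^k,2^l)$. Two integrations in $w$ therefore compensate for this factor. It follows that
\begin{equation}\label{osc}
|D_z^\alpha\partial_w^j\zeta^\pm|\leq C_{\alpha,j}N^{1+|\alpha|}M_\pm^j,\qquad
|D_z^\alpha\partial_w^j\Phi^\pm|\leq C_{\alpha,j}N^{2+|\alpha|}M_\pm^j .
\end{equation}

For $t,z\in\R^m$ and $w=(w_+,w_-)\in\R^2$ we now define
\begin{align*}
G(t,z,w)&=t\cdot z+g(z)+\sum_\pm\Big[\eta\,t\cdot\zeta^\pm(z,w_\pm)+\eta^2\Big(\pm\frac{w_\pm^2}2+\Phi^\pm(z,w_\pm)\Big)\Big],\\
f_N(t,z,w)&=\Lambda^{-1}G(\eta^2t,\Lambda z,\Lambda^{1/2}w).
\end{align*}
Finally, we normalize the Hessian of $G$ by setting
\[
A=W^{-1}(D^2G)W^{-1},\qquad W=\operatorname{diag}(\Id_{2m},\eta M_+,\eta M_-).
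\]

\begin{proposition}\label{block}
For $N$ large and $|t|\leq5\eta^2$, the matrix $A$ has $m+1$ eigenvalues of each sign, and $|A|+|A^{-1}|\leq C$. On $[-3,3]^{2m+2}$ we have $\|f_N\|_{C^1}\leq C$ and
\begin{equation}\label{detf}
\det D^2f_N=\eta^{4m+4}\Lambda^{h_++h_-}\det A,
\end{equation}
where the right-hand side is evaluated at $(\eta^2t,\Lambda z,\Lambda^{1/2}w)$.
\end{proposition}

\begin{proof}
By \eqref{osc} and $|t|\leq5\eta^2$, we have $A=A_0+O(\eta N^3)$, where
\[
A_0=\begin{pmatrix}0&\Id&Z\\ \Id&D^2g&0\\ Z^T&0&E\end{pmatrix}.
\]
Here $Z$ is the matrix with the two columns $M_\pm^{-1}\partial_w\zeta^\pm$, and $E$ is diagonal with entries $M_\pm^{-2}(\pm1+\bar q^\pm-q^\pm)$. In particular $|A_0|\leq C$.

The upper left $2m\times2m$ block of $A_0$ has determinant $(-1)^m$ and $m$ eigenvalues of each sign. Its inverse is $\left(\begin{smallmatrix}-D^2g&\Id\\ \Id&0\end{smallmatrix}\right)$. Its Schur complement is thus the symmetric $2\times2$ matrix $H=E+Z^T(D^2g)Z$. By \eqref{mean},
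\[
\pm H_{\pm\pm}=M_\pm^{-2}(1\pm\bar q^\pm)\geq c ,
\]
so $\det H\leq-c^2$ regardless of the off-diagonal entry. Hence $A_0$ has $m+1$ eigenvalues of each sign and $|A_0^{-1}|\leq C$. Since $\eta N^3\to0$, the same holds for $A$.

By the chain rule $\det D^2f_N=\eta^{4m}\det D^2G$, which gives \eqref{detf}. The $C^1$ bound follows from \eqref{osc}, because $M_\pm\leq\Lambda^{1/2}$.
\end{proof}

\subsection{Proof of Theorem~\ref{large}}\label{sec:pf1}
The rescaling $u(x)=R\tilde u(x/R)$ preserves the gradient and multiplies the curvature by $R^{-n}$. We may therefore assume $\Omega=(-1,1)^n$.

For (i), take $m=2$ and
\[
g(z)=\sin z_1+\sin z_2+\cos(z_1+z_2),\qquad e_1=(1,0),\quad e_2=(0,1),\quad e_3=(1,1).
\]
If $D^2g(z)=0$, then $\sin z_1=\sin z_2=\cos(z_1+z_2)=0$, which is impossible. Hence the six sets $U_i^\pm$ cover $\T^2$, and we can choose $h_\pm$ with $h_++h_-=1$. Proposition~\ref{block} then gives
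\[
\det D^2f_N\leq-cN^{-48}4^N\qquad\text{on }[-3,3]^6 .
\]
Set $u=\delta\big(f_N(x')+\frac12|x''|^2\big)$ for $(x',x'')\in\R^6\times\R^{n-6}$. We first choose $\delta$ small, independently of $N$, and then take $N$ large.

For (ii), take $m=1$, $e_i=1$ and $h_-=0$. Choose $g$ with $g''>0$ outside a short arc of $\T$, and $h_+=1$ outside a slightly longer arc. Then $f_N=\tilde f_N(t,z,w_+)-\frac12\eta^2w_-^2$. By Proposition~\ref{block}, $D^2\tilde f_N$ is Lorentzian everywhere, and $\det D^2\tilde f_N\to-\infty$ uniformly on $\{h_+(\Lambda z)=1\}$. The complement of this set in $\Omega$ has measure at most $\varepsilon$ if the arcs are short and $N$ is large. We conclude as before, with $\tilde f_N$ in place of $f_N$. \qed

\section{The nonlinear prescribed Gauss curvature problem: Semiglobal analysis}

\subsection{Solvability on every bounded domain: Theorem~\ref{main}}
We now pass from an inequality to the equation.

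\begin{theorem}\label{main}
Let $n\geq25$ and let $K\in C^\infty(\R^n)$ vanish nowhere. For every bounded open set $\Omega\subset\R^n$ and every $\varepsilon>0$ there is $u\in C^\infty(\overline\Omega)$ such that
\[
\frac{\det D^2u}{(1+|Du|^2)^{\frac{n+2}2}}=K\quad\text{in }\Omega,\qquad\|u\|_{C^1(\overline\Omega)}\leq\varepsilon .
\]
\end{theorem}

\begin{remark}
Taking $K\equiv-1$, we obtain graphs of constant negative curvature over arbitrarily large balls, as close in $C^1$ to a hyperplane as we wish.
\end{remark}

\begin{remark}
Positive $K$ is allowed as well. Thus, in these dimensions, condition \eqref{mass} is not necessary once nonconvex solutions are admitted.
\end{remark}

\begin{remark}
In contrast with \cite[Theorem 1]{FK}, no background solution is given and no smallness is assumed. On the other hand, we do not prescribe Cauchy data. Our solutions have several principal curvatures of each sign, so the linearized equation is ultrahyperbolic.
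\end{remark}

To explain the proof, write points of $\R^n$ as $(X,s)$ with $X\in\R^d$ and $d=n-1$. If $f(X)$ has small gradient and a very large Hessian determinant, then \eqref{gauss} only asks for a very small value of $u_{ss}$ when $u$ is close to $f$. This yields approximate solutions of arbitrarily high order. We are still free to choose the initial velocity in $s$. We choose it so that the linearized operator satisfies a weighted energy estimate, and then remove the remaining error by iteration.

By rescaling we may assume $\overline\Omega\subset(-1,1)^n$. We write $I=[-1,1]$. For functions of $(x,s)\in\R^d\times I$, the symbols $D$, $\operatorname{div}$ and $\Delta$ refer to $x$ only.

\subsection{An approximate solution}
Let $f_N$ be the function of six variables from the proof of Theorem~\ref{large}(i). Write $X=(X^{(1)},\dots,X^{(4)},X'')\in(\R^6)^4\times\R^{d-24}$ and set
\[
f(X)=\delta\Big(\sum_{i=1}^4f_N(X^{(i)})+\frac12|X''|^2\Big).
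\]
Here $\delta>0$ is fixed, independently of $N$, so that $\|f\|_{C^1([-3,3]^d)}\leq\varepsilon/2$.

Let $T$ be the diagonal matrix with entry $\Lambda^{1/2}$ for the variables $t$ and $X''$, and entry $\Lambda$ for the variables $z$ and $w$. On the box $T[-3,3]^d$ define
\[
F(x)=\Lambda f(T^{-1}x),\qquad y=DF,\qquad B=(D^2F)^{-1},
\]
\[
p=(Df)(T^{-1}x)=\Lambda^{-1}Ty,\qquad\sigma=\frac{\Lambda}{(\det D^2f)(T^{-1}x)} .
\]
We write $\varphi=\cO(\Lambda^\alpha)$ if, for each $k\geq0$, the derivatives of $\varphi$ of order $k$, in all its variables, are bounded by $C_kN^{C_k}\Lambda^\alpha$. We claim that
\begin{equation}\label{sizes}
\begin{gathered}
D^2F=\cO(1),\qquad p=\cO(1),\qquad y=\cO(\Lambda^{1/2}),\qquad B=\cO(\Lambda),\\
\sigma=\cO(\Lambda^{-3}),\qquad\sigma^{-1}=\cO(\Lambda^3).
\end{gathered}
\end{equation}
Indeed, each of the first four summands of $F$ is $\delta G(\eta^2\Lambda^{-1/2}t,z,\Lambda^{-1/2}w)$. Its Hessian is $\delta\,\tilde WA\tilde W$, where
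\[
\tilde W=\operatorname{diag}\big(\eta^2\Lambda^{-1/2}\Id_2,\ \Id_2,\ \eta M_+\Lambda^{-1/2},\ \eta M_-\Lambda^{-1/2}\big).
\]
We have $\tilde W=\cO(1)$ and $\tilde W^{-1}=\cO(\Lambda^{1/2})$. In these variables $A=\cO(1)$ by \eqref{osc}, since each $w$-derivative now costs a factor $M_\pm\Lambda^{-1/2}\leq1$. By Proposition~\ref{block}, also $A^{-1}=\cO(1)$. Together with \eqref{detf} and the bound on $Df$, this proves \eqref{sizes}.

Next we rewrite \eqref{gauss} by a partial Legendre transform. Given $\phi(x,s)$, let
\[
\Xi=x+BD\phi,\qquad J=D\Xi .
\]
Whenever $(x,s)\mapsto(T^{-1}\Xi,s)$ is a diffeomorphism onto its image, we can define $u$ by
\begin{equation}\label{legendre}
u(T^{-1}\Xi,s)=\Lambda^{-1}\big(F+y\cdot BD\phi-\phi\big).
\end{equation}
Since $B\,dy=dx$, the differential of the right-hand side is $\Lambda^{-1}(y\cdot d\Xi-\phi_s\,ds)$. Hence the full gradient of $u$ at $(T^{-1}\Xi,s)$ is $(p,-\Lambda^{-1}\phi_s)$. Taking Jacobians in $(x,s)$, and using that $p$ does not depend on $s$, we find that the Hessian determinant of $u$ is $-\phi_{ss}/(\sigma\det J)$. Thus \eqref{gauss} becomes
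\begin{equation}\label{eqphi}
P(\phi):=\phi_{ss}+\cG[\phi]=0,
\end{equation}
where
\[
\cG[\phi]=\sigma\,K(T^{-1}\Xi,s)\,\big(1+|p|^2+\Lambda^{-2}\phi_s^2\big)^{\frac{n+2}2}\det J .
\]
The linearization of $P$ has principal part $\partial_s^2+a^{ij}\partial_i\partial_j$, with
\[
a=\cG[\phi]\,J^{-1}B .
\]
This matrix is symmetric. Indeed, in the local coordinates $y$, the map $\Xi$ is the gradient of $x\cdot y-F+\phi$. So $JB$ is symmetric, and $J^{-1}B=B(JB)^{-1}B$.

\begin{proposition}\label{approx}
Let $\nu=\Lambda^{-9/5}$, let $\beta=\pm\Lambda^{-1/2}$ have the sign of $\sigma K$, and let $\phi_0=\frac12\beta s|y|^2$. For every fixed $j\geq1$ there is a function $\phi_j=\phi_0+\cO(\Lambda^{-3})$ on $T[-3,3]^d\times I$ with
\[
P(\phi_j)=\cO(\Lambda^{-3-2j}).
\]
Moreover, for $N$ large, the function $\gamma=\partial_s\log|\cG[\phi_j]|$ is bounded in $C^1$ uniformly in $N$, and the matrix $a$ associated with $\phi_j$ satisfies
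\begin{equation}\label{convex}
\gamma a-\partial_sa\geq2\nu^2\Id .
\end{equation}
\end{proposition}

\begin{proof}
Note that $BD\phi_0=\beta sy$. Hence, if $\phi=\phi_0+\varphi$ with $\varphi=\cO(\Lambda^{-3})$, then \eqref{sizes} gives
\begin{equation}\label{near}
T^{-1}(\Xi-x),\quad J-\Id,\quad\Lambda^{-1}\phi_s\quad\text{are all }\cO(\Lambda^{-1/2}).
\end{equation}
In particular $\cG[\phi]=\cO(\Lambda^{-3})$. If two such functions differ by $\cO(\Lambda^{-\alpha})$, their images under $\cG$ differ by $\cO(\Lambda^{-\alpha-2})$, since $B$ costs a factor $\Lambda$ and $\sigma$ gains a factor $\Lambda^{-3}$. Define
\[
\phi_{j+1}=\phi_0-\int_0^s\!\!\int_0^{s'}\cG[\phi_j]\,ds''\,ds' .
\]
By induction $\phi_{j+1}-\phi_j=\cO(\Lambda^{-3-2j})$. Hence $P(\phi_j)=\cG[\phi_j]-\cG[\phi_{j-1}]=\cO(\Lambda^{-3-2j})$.

Since $\sigma$ and $p$ do not depend on $s$, \eqref{near} gives
\[
\gamma=(\partial_sK/K)(T^{-1}x,s)+\cO(\Lambda^{-1/2}),
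\]
which is bounded in $C^1$. Finally, write $\phi_j=\phi_0+\varphi$. Then
\[
(\partial_sJ)B=\beta\,\Id+D(BD\varphi_s)B=\beta\,\Id+\cO(\Lambda^{-1}).
\]
Using $J^{-1}B=BJ^{-T}$, we obtain
\[
\gamma a-\partial_sa=\cG[\phi_j]\,J^{-1}(\partial_sJ)B\,J^{-T}\geq c\,|\sigma|\,\Lambda^{-1/2}\Id\geq cN^{-C}\Lambda^{-7/2}\Id .
\]
As $\nu^2=\Lambda^{-18/5}$, this proves \eqref{convex} for $N$ large.
\end{proof}

\subsection{An energy estimate for the linearized problem}
This subsection and Proposition~\ref{nm} below do not use the construction above. We consider a constant $\Gamma$ and a function $\gamma\in C^1(\R^d\times I)$ with
\begin{equation}\label{gamma}
|\gamma|+|\partial_s\gamma|+|D\gamma|\leq\Gamma-1 .
\end{equation}
For $0<\ell\leq1$, we denote by $H^r_\ell$ the space $H^r(\R^d)$ with the norm $\|(1-\ell^2\Delta)^{r/2}\cdot\|_{L^2}$.

\begin{proposition}\label{linear}
Let $0<\nu,\ell\leq1$, and let
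\[
L=\partial_s^2+a^{ij}\partial_i\partial_j+b^i\partial_i+b^0\partial_s
\]
have real coefficients in $C^1(I;C^l_b(\R^d))$ for all $l$, with $a$ symmetric. Assume that $\gamma a-\partial_sa\geq\nu^2\Id$. Assume also that every entry $\mathfrak c$ of $a$, $Da$, $D^2a$, $b$, $Db$, $\partial_sb$, where $b=(b^0,\dots,b^d)$, satisfies
\begin{equation}\label{coeff}
|D^l\mathfrak c|\leq C_l\,\nu\,\ell^{-l}\qquad\text{for all }l\geq0 .
\end{equation}
Then for every even $r\geq4$ and every $h\in C(I;H^r)$, the equation $Lw=h$ has a solution with
\[
\|w\|_{C^2(I;H_\ell^{r-4})}\leq C\ell^{-4}\|h\|_{C(I;H^r_\ell)} .
\]
The constant $C$ depends only on $d$, $r$, $\Gamma$ and the $C_l$.
\end{proposition}

\begin{proof}
Let $\varphi$ be smooth, compactly supported in $s\in(-1,1)$, and of Schwartz class in $x$. We first estimate $L_0=\partial_s^2+\operatorname{div}(aD\,\cdot)$. For $\lambda\geq1$ let $\rho=\lambda e^{\Gamma(s+1)}$, $\omega=\rho/\Gamma$ and $\psi=e^\omega\varphi$. Then
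\[
e^\omega L_0\varphi=S\psi-Y\psi+\gamma\rho\psi,
\]
where
\[
S\psi=L_0\psi+\rho^2\psi,\qquad Y\psi=2\rho\psi_s+(\Gamma+\gamma)\rho\psi .
\]
Integrating by parts on $\R^d\times I$ gives
\begin{align*}
-\int S\psi\,Y\psi={}&\int\rho\Big[(2\Gamma+\gamma)\psi_s^2+(\gamma a-\partial_sa)(D\psi,D\psi)+(2\Gamma-\gamma)\rho^2\psi^2\Big]\\
&+\int\Big[\partial_s\big((\Gamma+\gamma)\rho\big)\psi\psi_s+\rho\,\psi\,a(D\psi,D\gamma)\Big].
\end{align*}
The first integrand is at least $\rho(\psi_s^2+\nu^2|D\psi|^2+\rho^2\psi^2)$. The second is bounded by $C\rho|\psi|(|\psi_s|+\nu|D\psi|)$, so it can be absorbed when $\lambda$ is large. We now use $|S\psi-Y\psi|^2\geq-4S\psi\,Y\psi$, absorb the term $\gamma\rho\psi$ in the same way, and note that $e^\omega\varphi_s=\psi_s-\rho\psi$. For all large $\lambda$ we obtain
\begin{equation}\label{carleman}
\lambda\int e^{2\omega}\big(\varphi_s^2+\nu^2|D\varphi|^2+\varphi^2\big)\leq C\int e^{2\omega}|L_0\varphi|^2,
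\end{equation}
with $C$ independent of $\lambda$.

For higher order estimates we conjugate with the differential operator $Q=(1-\ell^2\Delta)^{r/2}$. With $\tilde b^i=b^i-\partial_ja^{ij}$, the formal adjoint of $L$ is
\[
L^*=L_0-\tilde b^i\partial_i-b^0\partial_s-(\partial_i\tilde b^i+\partial_sb^0).
\]
If $\mathfrak c$ satisfies \eqref{coeff}, the Leibniz rule shows that $Q\mathfrak cQ^{-1}$ has norm at most $C\nu$ on $L^2(\R^d)$. So does its adjoint $Q^{-1}\mathfrak cQ$. For the principal part we have
\[
Q^{-1}L_0Q-L_0=\partial_iQ^{-1}[a^{ij},Q]\partial_j .
\]
The commutator $[Q,a^{ij}]$ is a linear combination of the operators
\[
(\ell^{|\alpha|-1}\partial^\alpha a^{ij})\,\ell\,(\ell\partial)^{\alpha'},\qquad1\leq|\alpha|\leq r,\quad|\alpha'|\leq r-1 .
\]
By \eqref{coeff} for $Da$, the operator $[Q,a^{ij}]Q^{-1}\partial_i$ has norm at most $C\nu$ on $L^2$. By duality, so does $\partial_iQ^{-1}[a^{ij},Q]$. Altogether, for each $s$,
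\[
\|Q^{-1}L^*Q\varphi-L_0\varphi\|_{L^2}\leq C\big(\|\varphi_s\|_{L^2}+\nu\|D\varphi\|_{L^2}+\|\varphi\|_{L^2}\big).
\]
We fix $\lambda$, depending on $r$ but not on $\nu$ or $\ell$, so large that this error is absorbed in \eqref{carleman}. Then
\[
\|\varphi\|_{L^2(\R^d\times I)}\leq C\|Q^{-1}L^*Q\varphi\|_{L^2(\R^d\times I)} .
\]
By the Hahn--Banach theorem, there is $V\in L^2(\R^d\times I)$ with $\|V\|_{L^2}\leq C\|Qh\|_{L^2}$ and $\int V\,Q^{-1}L^*Q\varphi=\int h\,Q\varphi$ for all $\varphi$ as above. Thus $w=Q^{-1}V$ solves $Lw=h$ in distributions, and $\|w\|_{L^2(I;H^r_\ell)}\leq C\|h\|$, where $\|h\|$ is the norm in $C(I;H^r_\ell)$.

It remains to recover the $s$-derivatives. The equation reads
\[
\partial_s(w_s+b^0w)=h-a^{ij}\partial_i\partial_jw-b^i\partial_iw+(\partial_sb^0)w .
\]
The right-hand side has norm at most $C\ell^{-2}\|h\|$ in $L^2(I;H_\ell^{r-2})$. The average of $w_s+b^0w$ against a fixed test function of $s$ is controlled by the bound on $w$. Hence $w_s+b^0w$, and then $w$ and $w_s$, have norm at most $C\ell^{-2}\|h\|$ in $C(I;H_\ell^{r-2})$. Using the equation once more bounds $w_{ss}$ in $C(I;H_\ell^{r-4})$ by $C\ell^{-4}\|h\|$.
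\end{proof}

\subsection{Nash--Moser iteration and the proof of Theorem~\ref{main}}
The solution in Proposition~\ref{linear} depends on $r$ and $\ell$, so we do not have a single tame right inverse. We therefore carry out the iteration directly, letting $r$ increase slowly. We write $[v]=(v_s,Dv,D^2v)$, and $q$ for the corresponding independent variable.

\begin{proposition}\label{nm}
Let $\mu_0=6d+50$. Let $\cN(x,s,q)$ be smooth on $\R^d\times I\times\{|q|\leq1\}$, with $\cN(\cdot,\cdot,0)$ compactly supported. Assume that for all $l\geq0$
\begin{equation}\label{hyp}
|D^l_{x,s,q}\cN|\leq C_l\nu,\qquad\|\cN(\cdot,\cdot,0)\|_{C(I;H^l)}\leq C_l\nu^{\mu_0+1}.
\end{equation}
Assume also that the symmetric matrix $a_0=\partial\cN/\partial(D^2v)$ at $q=0$ satisfies $\gamma a_0-\partial_sa_0\geq2\nu^2\Id$, with $\gamma$ as in \eqref{gamma}. If $\nu$ is small enough, depending only on $d$, $\Gamma$ and the $C_l$, then
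\[
v_{ss}+\cN(x,s,[v])=0
\]
has a smooth solution on $\R^d\times I$ with $\|v\|_*:=\|v\|_{C^2(I;H^{d+4})}\leq\nu^2$.
\end{proposition}

\begin{proof}
Let $\theta_j=\nu^{-(3/2)^j}$. Starting from $v_0=0$, we construct functions $v_j$ with $\|v_j\|_*\leq\nu^2$ whose Fourier transform in $x$ is supported in $\{|\xi|\leq\theta_j\}$. Set
\[
E_j=\partial_s^2v_j+\cN(x,s,[v_j]).
\]
We claim that for each integer $\mu\geq\mu_0$ there is a number $\theta_*(\mu)$, independent of $j$ and $\nu$, with the following property. If $\theta_j\geq\theta_*(\mu)$ and $\|E_j\|_{C(I;L^2)}\leq\theta_j^{-\mu}$, then $v_{j+1}$ can be chosen so that
\begin{equation}\label{step}
\|v_{j+1}-v_j\|_*\leq\theta_j^{-\mu/2},\qquad\|E_{j+1}\|_{C(I;L^2)}\leq\theta_{j+1}^{-\mu-1}.
\end{equation}

To prove this, write $\theta=\theta_j$, and put $\ell=\theta^{-5/4}$ and $r=4\mu+20$. Let $L$ be the linearized operator at $v_j$. The Sobolev and Bernstein inequalities give
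\[
|D^l[v_j]|\leq C\nu^2\theta^{\max(l-2,0)},\qquad|D^l\partial_s[v_j]|\leq C\nu^2\theta^l,
\]
with $C=C(d,l)$. By the chain rule, the coefficients of $L$ satisfy \eqref{coeff} with constants independent of $j$ and $\nu$. Moreover $|a-a_0|+|\partial_s(a-a_0)|\leq C\nu^3$, so $\gamma a-\partial_sa\geq\nu^2\Id$ for small $\nu$. Thus Proposition~\ref{linear} applies. In the rest of the proof of the claim, constants may depend on $\mu$.

The formula
\[
E_j=\partial_s^2v_j+\cN(x,s,0)+[v_j]\cdot\int_0^1\partial_q\cN(x,s,\tau[v_j])\,d\tau
\]
shows that $\|E_j\|_{C(I;H^r)}\leq C\theta^r$. Therefore
\[
\|E_j\|_{C(I;H^r_\ell)}\leq C\big(\theta^{-\mu}+(\ell\theta)^r\big)\leq C\theta^{-\mu}.
\]
So there is $w$ with $Lw=-E_j$ and $\|w\|_{C^2(I;H^{r-4}_\ell)}\leq C\theta^{5-\mu}$. Let $\Pi$ be the Fourier projection onto $\{|\xi|\leq\theta^{3/2}\}$, and set $v_{j+1}=v_j+\Pi w$. Then
\[
\|\Pi w\|_*\leq C\theta^{\frac32(d+4)+5-\mu}=C\theta^{\frac32d+11-\mu}.
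\]
The new error is $-L(1-\Pi)w$ plus a Taylor remainder that is quadratic in $[\Pi w]$. Since $\ell\theta^{3/2}=\theta^{1/4}$, we get
\[
\|E_{j+1}\|_{C(I;L^2)}\leq C\theta^3\,\theta^{-\frac{r-4}4}\,\theta^{5-\mu}+C\|\Pi w\|_*^2\leq C\theta^{3d+22-2\mu}.
\]
For $\mu\geq\mu_0$ we have
\[
\tfrac32d+11-\mu\leq-\tfrac12\mu-1,\qquad3d+22-2\mu\leq-\tfrac32(\mu+1)-1 .
\]
Thus \eqref{step} holds once $\theta$ exceeds the constants above. This proves the claim.

For small $\nu$, the claim applies to $j=0$ with $\mu=\mu_0$. Having used the exponent $\mu_j$ at step $j$, we put $\mu_{j+1}=\mu_j+1$ if $\theta_{j+1}\geq\theta_*(\mu_j+1)$, and $\mu_{j+1}=\mu_j$ otherwise. Since $\sum_j\theta_j^{-\mu_0/2}\leq\nu^2$ for small $\nu$, the iteration continues indefinitely. Since $\theta_j\to\infty$, also $\mu_j\to\infty$.

For every $l$, the norm of $v_{j+1}-v_j$ in $C^2(I;H^l)$ is at most $C(l)\,\theta_j^{(3l-\mu_j)/2}$, which is summable. So $v_j$ converges in all these spaces to a solution $v$. The equation then gives the higher $s$-derivatives, and $v$ is smooth.
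\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $j=d+\mu_0+1$, and let $\nu$, $\phi_j$, $a$ and $\gamma$ be as in Proposition~\ref{approx}. Take $\chi_0\in C_c^\infty((-3,3)^d)$ with $0\leq\chi_0\leq1$ and $\chi_0=1$ on $[-2,2]^d$, and put $\tilde\chi(x)=\chi_0(T^{-1}x)$. Using a second cutoff of the same kind, we extend $\gamma$ from $\operatorname{supp}\tilde\chi\times I$ to $\R^d\times I$ so that \eqref{gamma} holds with $\Gamma$ independent of $N$. On $\R^d\times I$ consider the equation
\begin{equation}\label{extended}
\tilde\chi\,\Lambda^2P(\phi_j+\Lambda^{-2}v)+(1-\tilde\chi)\big(v_{ss}-2\nu^2e^{\Gamma(s+1)}\Delta v\big)=0 .
\end{equation}
It has the form $v_{ss}+\cN(x,s,[v])=0$. We check the hypotheses of Proposition~\ref{nm}.

First, $\cN(x,s,0)=\tilde\chi\Lambda^2P(\phi_j)$ is $\cO(\Lambda^{-1-2j})$ and is supported in a set of volume at most $C\Lambda^d$. This gives the second bound in \eqref{hyp}.

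Next, for $|q|\leq1$ the term $\Lambda^{-2}v$ changes $\Xi$, $J$ and $\Lambda^{-1}\phi_s$ by $\cO(\Lambda^{-1})$, as functions of $(x,s,q)$. Since $\sigma=\cO(\Lambda^{-3})$, we get $\cN=\cO(\Lambda^{-2})$. As $\nu=\Lambda^{-9/5}$, the first bound in \eqref{hyp} follows. The constants in both bounds are independent of $N$.

Finally, $a_0=\tilde\chi a-2(1-\tilde\chi)\nu^2e^{\Gamma(s+1)}\Id$. By \eqref{convex} and \eqref{gamma},
\[
\gamma a_0-\partial_sa_0=\tilde\chi(\gamma a-\partial_sa)+2(1-\tilde\chi)\nu^2e^{\Gamma(s+1)}(\Gamma-\gamma)\Id\geq2\nu^2\Id .
\]

For $N$ large, Proposition~\ref{nm} thus provides a smooth solution $v$ of \eqref{extended}. The function $\phi=\phi_j+\Lambda^{-2}v$ solves \eqref{eqphi} on $T[-2,2]^d\times I$, and the three quantities in \eqref{near} tend to zero uniformly as $N\to\infty$. In particular $|J-\Id|\leq\frac12$. So, for each $s$, the map $\Xi(\cdot,s)$ is a diffeomorphism of the convex set $T[-2,2]^d$ onto its image. Since also $|T^{-1}(\Xi-x)|\leq\frac12$, Brouwer's theorem shows that the image of $T^{-1}\Xi(\cdot,s)$ contains $[-1,1]^d$.

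Hence \eqref{legendre} defines a smooth solution $u$ of \eqref{gauss} on $(-1,1)^n\supset\overline\Omega$. At the point $(T^{-1}\Xi,s)$, its value is $f(T^{-1}x)+o(1)$ and its gradient is $(p,o(1))$, uniformly as $N\to\infty$. Thus $\|u\|_{C^1(\overline\Omega)}\leq\varepsilon$ for $N$ large.
\end{proof}

\section{Conclusion and perspectives}\label{sec:end}

By Theorem~\ref{main}, for $n\geq25$ no bounded part of $\R^n$ can obstruct the existence of a graph with prescribed nonvanishing Gauss curvature. The graphs we construct oscillate faster and faster as the domain grows, so they do not converge to an entire solution. The following question remains open.

\smallskip
\noindent\emph{Is there, for some $n\geq3$, an entire graph over $\R^n$ with $K\leq-1$, or even with $K\equiv-1$?}
\smallskip

For $n\geq6$, Theorem~\ref{large} shows that a negative answer cannot come from a bound on the radius, as it does for surfaces.

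We do not expect the dimension $25$ to be optimal. It comes from the four copies of $f_N$ that we use to make the coefficients of the linearized operator smaller than the square root of the lower bound in \eqref{convex}. We also do not know whether the pointwise analogue of \eqref{heinz} holds for $n=3,4,5$, or for Lorentzian Hessians in any dimension $n\geq3$. By Theorem~\ref{large}(ii), a proof in these cases could not rely on a bound for the total curvature.

\end{document}
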